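\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{LEM}[TEO]{Lemma}
\newtheorem{PLEM}[TEO]{Projection Lemma}
\newtheorem{COR}[TEO]{Corollary}
\newtheorem{CLA}[TEO]{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\Co{\mathbb C}
\newcommand\cO{\mathcal O}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[A logarithmic Castelnuovo--Severi inequality]{A logarithmic Castelnuovo--Severi inequality on a very general abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setlength{\parskip}{.1 in}

\begin{abstract}
Let $C$ be a curve of geometric genus $h$ and degree $d$ on a very general principally polarized abelian variety of dimension $g$. We show that a map of degree $2\le k\le e^{g/14}$ from the normalization of $C$ to any smooth curve has $O((\log k)^{5/2}g^{-1/2}d)$ ramification points. In particular, for fixed $\varepsilon>0$, every curve with $h\geq g^{-1/2+\varepsilon}d$ has gonality superpolynomial in $g$. The inequality comes from a nef divisor on the Hilbert scheme of points, which we obtain by specializing to abelian varieties built from Barnes--Wall lattices and projecting at random.
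\end{abstract}

\maketitle

\section{Introduction and Results}

The \emph{gonality} $\gon(C)$ of an irreducible complex projective curve $C$ is the least degree of a non-constant map from its normalization to $\mathbb P^1$. The gonalities of the curves on a variety $X$ control its measures of irrationality. For example, the preimage of a general line under a dominant rational map $X\dashrightarrow\mathbb P^{\dim X}$ of degree $k$ has gonality at most $k$. The least such $k$ is the degree of irrationality $\irr(X)$.

Let $A$ be a very general abelian variety of dimension $g$. Pirola \cite{P} proved that $A$ contains no hyperelliptic curve if $g\ge3$. Answering a question of \cite{BDELU}, Voisin \cite{V} showed that the least gonality of a curve on $A$ tends to infinity with $g$, and Martin \cite{M} obtained a linear lower bound. The inequality $\irr(A)\geq g+1$ of Alzati and Pirola \cite{AP} was improved to $\irr(A)\ge(3g+1)/2$, for $g\geq3$, by Colombo, Martin, Naranjo and Pirola \cite{CMNP}; see \cite{CM} for a survey. The known constructions have far larger degree. Even for Jacobians, the recent upper bound of Moretti and Rojas \cite{MR} is $\irr\le2^g$.

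The arguments of \cite{V,M,CMNP} use the fact that the fibers of a pencil are rationally equivalent. In this note we count instead how often the points of a fiber collide.

Let $(A,\theta)$ be a principally polarized abelian variety (ppav). A \emph{family of length $k$} on $A$ is a closed subscheme $Z\subset A\times R$, where $R$ is a smooth connected projective curve, such that the projection $p:Z\to R$ is finite and flat of degree $k$. We write $[Z]$ for the push-forward to $A$ of the fundamental $1$-cycle of $Z$, and we set
$$\delta(Z):=-\deg p_*\cO_Z .$$
The numbers $\theta\cdot[Z]$ and $\delta(Z)$ are the degrees on $R$ of the usual divisor classes $\theta_k$ and $\delta$ of the Hilbert scheme $\mathrm{Hilb}^k(A)$.

\begin{remark}\label{remark}
Let $C$ be the normalization of an irreducible curve of degree $d=\theta\cdot C$ in $A$. Let $f:C\to R$ have degree $k$ and ramification divisor of degree $r$. The image $Z$ of $C$ in $A\times R$ is a family of length $k$ with $\theta\cdot[Z]=d$. Since $p_*\cO_Z\subset f_*\cO_C$ is an inclusion of bundles of the same rank, we have $r\le 2\delta(Z)$. An upper bound for $\delta(Z)$ in terms of $\theta\cdot [Z]$ is therefore an inequality of Castelnuovo--Severi type.
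\end{remark}

On every ppav the class $(k+1)\theta$ separates subschemes of length $k$ (see \cite{BSz,Ca}), which gives $\delta(Z)\le(k+1)\,\theta\cdot[Z]$. In general the constant has to be linear in $k$: a pencil of degree $k$ on an elliptic curve of degree $1$ has $\delta=k$. Bounds through the Seshadri constant, in the manner of Buser--Sarnak \cite{BS} and Lazarsfeld \cite{L1}, treat the points of a fiber two at a time and are also linear in $k$. Our main result is that on a very general ppav the dependence on $k$ is polylogarithmic, and that the constant tends to zero as $g$ grows.

\begin{TEO}\label{mainthm}
Let $(A,\theta)$ be a very general ppav of dimension $g$ and let $2\le k\le e^{g/14}$. Put
$$\rho(k,g):=\kappa\,\frac{(\log k)^{5/2}}{\sqrt g},\qquad \kappa:=3\cdot10^6 .$$
Then every family $Z$ of length $k$ on $A$ satisfies
$$\delta(Z)\le\rho(k,g)\;\theta\cdot[Z].$$
Equivalently, $\rho(k,g)\,\theta_k-\delta$ is nef on $\mathrm{Hilb}^k(A)$.
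\end{TEO}

An ample line bundle separating $k$ points of $A$ can only give a constant at least $1$, whereas $\rho(k,g)\to0$ as soon as $\log k=o(g^{1/5})$. The main geometric consequence concerns individual curves, with arbitrary singularities.

\begin{COR}\label{curves}
Let $C$ be the normalization of an irreducible curve of degree $d$ on a very general ppav of dimension $g$, and let $h$ be its genus. A map of degree $2\le k\le e^{g/14}$ from $C$ to a smooth curve has ramification divisor of degree at most $2\rho(k,g)\,d$. In particular
$$\log\gon(C)\ \ge\ \min\left\{\frac g{14},\ \Big(\frac{h\sqrt g}{\kappa\, d}\Big)^{2/5}\right\}.$$
\end{COR}

Thus, for fixed $\varepsilon>0$, all curves with $h\geq g^{-1/2+\varepsilon}d$ have superpolynomial gonality. We give two situations in which the ramification is automatically large compared with the degree. The first concerns Kanev's construction \cite{K} of Prym--Tyurin varieties, which uniformizes $\mathcal A_6$ by covers of $\mathbb P^1$ of degree $27$ \cite{ADFIO}. The second is the setting of \cite{CMNP}.

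\begin{COR}\label{appl}
There is an absolute constant $c>0$ such that the following hold for a very general ppav $A$ of dimension $g\geq2$.
\begin{enumerate}
\item Suppose that $A$ is the Prym--Tyurin variety of an effective symmetric correspondence without fixed points on a smooth curve $C$, and that the Abel--Prym--Tyurin map $C\to A$ is birational onto its image. Then $\gon(C)\ge\exp(cg^{1/5})$.
\item We have $\irr(A)\ge\exp(cg^{1/5})$.
\end{enumerate}
\end{COR}

We do not prove that \emph{every} curve on $A$ has superpolynomial gonality, and we obtain no new bound for the degree of uni-irrationality. Corollary \ref{curves} says nothing when the degree is very large compared with the genus. Some restriction of this kind is inherent in the method, since $\rho(2,g)$ cannot be replaced by a number smaller than $1/g$. Indeed, a curve of multiplicity $\mu$ at the origin gives a family $\{0,x\}$ with $\delta=\mu$, and the Seshadri constant of $\theta$ is at most $(g!)^{1/g}\leq g$.

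The strategy of specializing to a non-simple abelian variety and projecting to a factor goes back to \cite{P}. We specialize to $B\otimes\Lambda$, up to isogeny, where $B$ is very general of dimension about $\log k$ and $\Lambda$ is a Barnes--Wall lattice \cite{BW}. These lattices already appear in \cite{BS} in connection with long periods. About $\log k$ random projections to $B$ distinguish any $k$ points up to torsion, and together they have small degree. The use of four-wise independent signs for such projections is borrowed from \cite{AMS}. We also need to know that curves on $B$ impose exponentially many conditions on theta functions of a fixed order (Claim \ref{claim}). The closest earlier result is the exponential lower bound of Engel and Schreieder \cite{ES} for the degree of such curves, whose proof is quite different.

Section 2 deduces the results above from Claim \ref{claim}. Section 3 proves the claim by means of degenerations of toric rank one.

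\section{Proofs}

We say that a line bundle $M$ on $Y$ \emph{separates length $k$} if $H^0(Y,M)\to H^0(W,M|_W)$ is onto for every subscheme $W\subset Y$ of length at most $k$. A divisor representing $\theta$ is denoted by $\Theta$. Throughout this section we assume the following.

\begin{CLA}\label{claim}
Every curve on a very general ppav $(B,\Theta)$ of dimension $b\ge2$ imposes at least $(4/3)^{(b-1)/3}$ conditions on $H^0(B,72\Theta)$.
\end{CLA}

\begin{LEM}\label{sep}
Let $k\ge2$. Let $B_1,\dots,B_\ell$ be very general ppavs, with repetitions allowed, of dimensions $b_i\ge 11\log k+1$. Then $\boxtimes_i\,\cO_{B_i}((72b_i+1)\Theta)$ separates length $k$ on $\prod_i B_i$.
\end{LEM}

\begin{proof}
A subscheme of the product is contained in the product of its images in the factors, so it suffices to treat one factor $B$, of dimension $b$. Let $W\subset B$ have length at most $k$, and let $\mathfrak b\subset I_W$ be the base ideal of $H^0(I_W(72\Theta))$. Since $(4/3)^{(b-1)/3}>k$, Claim \ref{claim} shows that the zero locus of $\mathfrak b$ is finite.

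The multiplier ideal $\mathcal J=\mathcal J(\mathfrak b^b)$ therefore has finite colength. By Skoda's theorem $\mathcal J\subset\mathfrak b$ \cite[9.6.21]{L2}. By Nadel vanishing $H^1(\mathcal J((72b+1)\Theta))=0$ \cite[9.4.15]{L2}. Hence the sections of $(72b+1)\Theta$ surject onto $\cO_B/\mathcal J$, and so onto $\cO_W$.
\end{proof}

Let $Y$ be an abelian variety and let $\mathcal G$ be a coherent sheaf on $Y\times R$ which is flat over $R$, with support finite over $R$. We write $[\mathcal G]$ for the push-forward to $Y$ of its $1$-cycle. By Riemann--Roch, for any line bundle $M$ on $Y$,
\begin{equation}\label{RR}
\deg p_*(\mathcal G\otimes M)=\deg p_*\mathcal G+M\cdot[\mathcal G].
\end{equation}

\begin{LEM}\label{filt}
Suppose that, over the generic point of $R$, the sheaf $\mathcal G$ is generated by the images of morphisms $P\boxtimes\cO_R\to\mathcal G$ with $P\in\mathrm{Pic}^0(Y)$. Then there are families $Z_j$ on $Y$, supported in the support of $\mathcal G$ and of total length $\mathrm{rk}\,p_*\mathcal G$, such that
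$$\sum_j[Z_j]=[\mathcal G],\qquad -\deg p_*\mathcal G\le\sum_j\delta(Z_j).$$
\end{LEM}

\begin{proof}
The image of a non-zero morphism $P\boxtimes\cO_R\to\mathcal G$ is $P\otimes\cO_{Z_1}$ for a family $Z_1$. Its saturation $\mathcal G_1\subset\mathcal G$ has $[\mathcal G_1]=[Z_1]$, and $-\deg p_*\mathcal G_1\le\delta(Z_1)$ by \eqref{RR}. Now apply induction on the rank to $\mathcal G/\mathcal G_1$.
\end{proof}

A reduced family may become non-reduced under specialization, and a projection to a small factor will not embed the limit. The next lemma says that it is enough to distinguish the points of the support.

\begin{PLEM}\label{projlem}
Let $f:A\to A'$ be a homomorphism of abelian varieties, and let $M$ be a line bundle on $A'$ which separates length $k$. Let $Z$ be a family of length at most $k$ on $A$, supported on the graphs of distinct maps $x_i:R\to A$. Suppose that $x_i-x_j$ is torsion whenever $f\circ x_i=f\circ x_j$. Then
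$$\delta(Z)\le f^*M\cdot[Z].$$
\end{PLEM}

\begin{proof}
We first reduce to the case in which the maps $f\circ x_i$ are distinct. The differences $x_i-x_j$ killed by $f$ are constant, and they generate a finite subgroup $T\subset\ker f$. Let $\pi:A\to A/T$ be the quotient. As $\pi_*\cO_A$ is a sum of torsion line bundles, Lemma \ref{filt} applies to $(\pi\times1)_*\cO_Z$. It suffices to prove the inequality for each of the resulting families on $A/T$, and this gives the reduction.

Let $F=\Co(R)$ and let $\mathcal R$ be the coordinate ring of the generic fiber $Z_F=\bigsqcup Z_i$, where $Z_i$ is supported at $x_i\in A(F)$. Let $\mathcal R'\subset\mathcal R$ be the coordinate ring of the scheme-theoretic image of $Z_F$ in $A'_F$. Since the points $f(x_i)$ are distinct, $\mathcal R'$ contains the idempotent $\epsilon_i$ of each $Z_i$.

Choose linear coordinates on $T_0A$, and let $\ell_1,\dots,\ell_g\in\widehat\cO_{A,0}$ be the components of the logarithm. Define $\nu_j\in\mathcal R$ by $\nu_j|_{Z_i}=\ell_j(x-x_i)$. The $\nu_j$ generate $\mathcal R$ as an $\mathcal R'$-algebra. Let $\mathcal R_n$ be the $\mathcal R'$-span of the monomials $\nu^\alpha$ with $|\alpha|\le n$, with $\mathcal R_{-1}=0$. Let $\mathcal F_n\subset(f\times1)_*\cO_Z$ be the saturated subsheaf with generic fiber $\mathcal R_n$. This is a finite filtration by $\cO_{A'\times R}$-modules, and its quotients $\mathcal G_n=\mathcal F_n/\mathcal F_{n-1}$ are flat over $R$.

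The classes of the $\nu^\alpha$ with $|\alpha|=n$ are rational sections which generically generate $\mathcal G_n$. We check that they are regular at every $t\in R$. This can be done analytically. Choose a branch $(y_1,\dots,y_g)$ of the inverse of $\exp:T_0A\to A$ near each point of $Z_t$. The $y_j$ are holomorphic functions on $Z$ over a neighborhood of $t$. Over the field of meromorphic germs at $t$ we have
$$y_j=\nu_j+\sum_i (y_j\circ x_i)\,\epsilon_i .$$
The sum belongs to the scalar extension of $\mathcal R'$. So $\nu^\alpha$ has the same class in $\mathcal G_n$ as the holomorphic section $y^\alpha$ of $\mathcal F_n$, as required.

We may therefore apply Lemma \ref{filt} to each $\mathcal G_n$. We get families $Z'_j$ of length at most $k$ on $A'$ with $\sum[Z'_j]=f_*[Z]$ and $\delta(Z)\le\sum\delta(Z'_j)$. By hypothesis the bundles $p_*(\cO_{Z'_j}\otimes M)$ are globally generated, so $\delta(Z'_j)\le M\cdot[Z'_j]$ by \eqref{RR}.
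\end{proof}

We now construct the special abelian varieties.

\begin{LEM}\label{BW}
Let $(B,\theta_B)$ be a ppav and let $i\ge0$. There are a ppav $(A_i,\theta_i)$ isogenous to $B^{4^i}$ and a finite non-empty family of homomorphisms $f_v:A_i\to B$ with the following properties.
\begin{enumerate}
\item The average of the classes $f_v^*\theta_B$ is $2^{-i}\theta_i$.
\item If $F\supset\Co$ is a field and $y\in A_i(F)$ is not torsion, then $f_v(y)\ne0$ for at least one third of the indices $v$.
\end{enumerate}
\end{LEM}

\begin{proof}
Index the coordinates of $\mathbb R^{4^i}$ by $\mathbb F_2^{2i}$, and put $(x,y)=2^{-i}\sum_a x_ay_a$. Let $v$ run through the vectors $((-1)^{Q(a)})_a$, where $Q$ is a polynomial function of degree at most $2$ on $\mathbb F_2^{2i}$.

For any such $Q$, the function $a\mapsto Q(a+w)+Q(a)$ is affine. Hence
$$\Big(\sum_a(-1)^{Q(a)}\Big)^2=\sum_w\sum_a(-1)^{Q(a+w)+Q(a)}$$
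is divisible by $4^i$. It follows that all the products $(v,v')$ are integers.

Given at most four points of $\mathbb F_2^{2i}$, some product of two affine functions is $1$ at the first point and $0$ at the others. So the coordinates of a uniformly random $v$ are four-wise independent uniform signs. Expanding the powers gives
\begin{equation}\label{moments}
\mathbb E\,(v,x)^2=2^{-i}(x,x),\qquad \mathbb E\,(v,x)^4\le3\big(\mathbb E\,(v,x)^2\big)^2 .
\end{equation}
By Cauchy--Schwarz, if $x\neq 0$ then $(v,x)\ne0$ with probability at least $1/3$. In particular the vectors $v$ generate an integral lattice $\Lambda$ of rank $4^i$.

The tensor product of $\theta_B$ with the form $(\ ,\ )$ is a polarization on $B\otimes\Lambda$. It is the pull-back of a principal polarization $\theta_i$ by an isogeny $\pi:B\otimes\Lambda\to A_i$ \cite[4.1.2]{BL}. Let $f_v:A_i\to B$ be the adjoint of $b\mapsto\pi(b\otimes v)$ with respect to the principal polarizations. Then
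$$f_v(\pi(b\otimes x))=(v,x)\,b .$$
So (1) follows from the first identity in \eqref{moments}.

For (2), identify $A_i(F)\otimes\Q$ with $B(F)\otimes\Lambda\otimes\Q$. Choose a linear form $\psi$ on $B(F)\otimes\Q$ such that $x=(\psi\otimes1)(y)$ is non-zero. Then $\psi(f_v(y))=(v,x)$, which is non-zero with probability at least $1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Put $b=\lceil11\log k\rceil+1$ and $s=\lceil5\log k\rceil$. Then $b\le14\log k\le g$ and $s\le6.5\log k$. Let $a\geq0$ be the largest integer with $b(1+4+\dots+4^a)\le g$. The difference between the two sides is less than $4^{a+1}b$. Expanding it in powers of $4$, with an unrestricted coefficient for $4^a$, we can write
$$g=\sum_{i=0}^a4^ib_i,\qquad b\le b_i\le5b .$$
Let $B_i$ be a very general ppav of dimension $b_i$, and let $(A_i,\theta_i)$ be obtained from $B_i$ by Lemma \ref{BW}. Put $n_i=72b_i+1$. On the $g$-dimensional ppav $A^\circ=\prod_iA_i$ consider the class
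$$H=s\sum_{i=0}^a2^{-i}n_i\,\theta_i .$$

We first show that every family $Z$ of length $k$ on $A^\circ$ satisfies
\begin{equation}\label{special}
\delta(Z)\le2H\cdot[Z].
\end{equation}
Both sides are multiplied by the degree under a finite base change. So we may assume that $Z$ is supported on the graphs of at most $k$ maps $x_j:R\to A^\circ$. For each $i$, choose $s$ of the homomorphisms $f_v:A_i\to B_i$ independently and uniformly at random. Together they define
$$f:A^\circ\to\prod_iB_i^{\,s}.$$
Let $M$ be the exterior product of the bundles $\cO_{B_i}(n_i\Theta)$ over all the factors of the target. It separates length $k$ by Lemma \ref{sep}.

By Lemma \ref{BW}(2), the probability that $f$ kills some non-torsion difference $x_j-x_{j'}$ is at most $\binom k2(2/3)^s<1/2$. By Lemma \ref{BW}(1), the non-negative random variable $f^*M\cdot[Z]$ has mean $H\cdot[Z]$. It therefore exceeds $2H\cdot[Z]$ with probability at most $1/2$. Some $f$ avoids both events, and the Projection Lemma applied to it gives \eqref{special}.

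Now let $Z$ be a family of length $k$ on a very general ppav $A$. The relative Hilbert scheme of points over the moduli space of ppavs with level structure is projective. Since $A$ is very general, the $1$-cycle defined by $R\to\mathrm{Hilb}^k(A)$ specializes to an effective $1$-cycle on $\mathrm{Hilb}^k(A^\circ)$. Its components, normalized and repeated according to multiplicity, give families $Z_j$ of length $k$ on $A^\circ$. Specialization preserves degrees of line bundles, and commutes with pull-back to the flat universal family and with push-forward. Hence $\sum\delta(Z_j)=\delta(Z)$, and $\gamma=\sum[Z_j]$ is the specialization of $[Z]$.

The cohomology class of a $1$-cycle on a very general ppav is a multiple of $\theta^{g-1}$ \cite{Mat}. The same then holds for $\gamma$, and so $\theta_i\cdot\gamma=(4^ib_i/g)\,\theta\cdot[Z]$. By \eqref{special},
$$\delta(Z)\le\Big(\frac{2s}g\sum_{i=0}^a2^in_ib_i\Big)\,\theta\cdot[Z].$$
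Finally $n_ib_i\le73\cdot25\,b^2$ and $\sum_i2^i<2^{a+1}\le2\sqrt{g/b}$. The factor in parentheses is thus at most $7300\,s\,b^{3/2}/\sqrt g$, which is at most $\rho(k,g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
The first assertion follows from Theorem \ref{mainthm} and Remark \ref{remark}. For the second, let $k=\gon(C)$. We have $k\geq2$, as $A$ contains no rational curve. If $k\le e^{g/14}$, then Riemann--Hurwitz gives $2h\le2h-2+2k\le2\rho(k,g)\,d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{appl}]
(1) Let $h$ be the genus of $C$, let $n$ be the degree of the correspondence, and let $m$ be the exponent. The induced endomorphism $u$ of $JC$ acts as $1-m$ on $A=\mathrm{Im}(1-u)$ and as the identity on the complementary abelian subvariety. The Abel--Prym--Tyurin curve has class $m\theta^{g-1}/(g-1)!$ \cite[Ch.~12]{BL}, so $d=mg$. As there are no fixed points, the Lefschetz formula reads $0=2n-2(h-mg)$. Hence $h\ge d$, and Corollary \ref{curves} applies.

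(2) A dominant rational map $A\dashrightarrow\mathbb P^g$ of degree $k$ is given by a linear system without fixed components inside some $|m\Theta|$, after translating $\Theta$. Let $\sigma:Y\to A$ be a smooth model on which the map is a morphism, and let $L$ be the pull-back of a hyperplane. Then $m\sigma^*\Theta\sim L+E$, with $E$ effective and exceptional. Write $K_Y$ for the effective exceptional canonical divisor. It contains every exceptional prime divisor.

By \cite[Prop.~3.5]{EL}, the pair $(A,\frac1mD)$ is log canonical for every $D\in|m\Theta|$. So if an exceptional prime divisor has coefficient $\alpha\ge1$ in $K_Y$, its coefficient in $E$ is at most $m(\alpha+1)\le2m\alpha$. Thus $E\le2mK_Y$.

The preimage $C\subset Y$ of a general line is smooth and connected, and is not contained in the exceptional locus. Its degree $d$ satisfies $md=k+E\cdot C\le k+2mK_Y\cdot C$. By adjunction, the ramification divisor of $C\to\mathbb P^1$ has degree $r=K_Y\cdot C+(g+1)k$. Hence $d\le2r$. By Corollary \ref{curves}, either $k>e^{g/14}$ or $\rho(k,g)\ge1/4$.
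\end{proof}

\section{Degeneration and Proof of Claim \ref{claim}}

Put $N=72$. For a subset $S$ of a ppav $(A,\Theta)$ over an algebraically closed field, let $\eta(S)$ be the number of conditions that $S$ imposes on $H^0(A,N\Theta)$. Translation of $S$ by an $N$-torsion point does not change $\eta(S)$. In this section a \emph{curve} is a non-empty closed subset of pure dimension one, possibly reducible.

We recall the degenerations of toric rank one (see \cite{Mu,FC}, and \cite{DHS} for an earlier application of degenerate theta functions to linear systems). Let $B$ be a ppav of dimension $p$ with period matrix $\tau$. Let $c\in\Co^p$, and denote its image in $B$ by the same letter. The period matrices
$$\begin{pmatrix}\sigma&{}^tc\\ c&\tau\end{pmatrix},\qquad q=e^{2\pi i\sigma}\to0,$$
define a ppav $A$ of dimension $p+1$ over the algebraically closed field $K$ of convergent Puiseux series in $q$. We normalize the valuation by $\val q=1$.

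We have $A(K)=G(K)/\langle(q,c)\rangle$, where $G$ is the extension of $B$ by $\mathbb G_m$ with class $\pm c\in B\cong\mathrm{Pic}^0(B)$. A point $x\in G(K)$ is represented by a pair $(z,w)$, where $z\in K^*$ and $w\in K^p$ has no pole. Put
$$\val(x)=\val(z)\in\Q,\qquad\beta(x)=w(0)\in B .$$
For $S\subset A(K)$ we write $\widetilde S$ for its preimage in $G(K)$. The sections of $N\Theta$ on $A$ are the series
\begin{equation}\label{theta}
\Phi(z,w)=\sum_{j\in\Z}q^{j^2/2N}z^j\,\varphi_j(w+jc/N),\qquad\varphi_j=\varphi_{j+N}\in H^0(B,N\Theta)\otimes K .
\end{equation}

The first lemma is a form of the Horace method \cite{H}. Let $J=[-\frac12+\frac2N,\ \frac12-\frac2N]$.

\begin{LEM}\label{horace}
Let $S\subset A(K)$ and let $u_0$ be irrational. Let $S_+$ (resp.\ $S_-$) be the set of points $\beta(x)$ with $x\in\widetilde S$, $\val(x)\in J$ and $\val(x)>u_0$ (resp.\ $\val(x)<u_0$). Then
$$\eta(S)\ge \eta(S_+)+\eta(S_-+c/N).$$
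\end{LEM}

\begin{proof}
Let $V$ be the space of sections \eqref{theta} which vanish on $S$ and have $\varphi_j=0$ for $j\not\equiv0,1$ modulo $N$. Then $\eta(S)\ge2N^p-\dim_KV$. For $0\neq\Phi\in V$, the numbers
$$v_0=\val\varphi_0,\qquad v_1=\val\varphi_1+\tfrac1{2N}+u_0$$
are distinct. If $v_j$ is the smaller one, let $\mathrm{in}(\Phi)$ be the leading coefficient of $\varphi_j$, placed in the $j$-th summand of $H^0(B,N\Theta)^{\oplus2}$.

These initial forms span a space of dimension at least $\dim_KV$. To see this, fix a basis of $H^0(B,N\Theta)$, and put a basis of $V$ in reduced echelon form with respect to a maximal minor of least weighted valuation. Each basis vector attains its weighted valuation at its pivot, so the initial forms are independent.

Let $x\in\widetilde S$ with $u=\val(x)\in J$. The $j$-th term of $\Phi(x)$ has valuation at least $T_j=\val\varphi_j+j^2/2N+ju$. For $j\in\{0,1\}$ we have $|j+Nu|<N/2$. So if $\varphi_j\neq0$ and $n\ne0$, then
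$$T_{j+nN}-T_j=n(j+Nu)+n^2N/2>0 .$$
Moreover $T_0=v_0$ and $T_1=v_1+u-u_0$.

If $v_0<v_1$ and $u>u_0$, then $T_0$ is smaller than all the other $T_j$, and $\Phi(x)=0$ forces $\mathrm{in}(\Phi)$ to vanish at $\beta(x)$. If $v_1<v_0$ and $u<u_0$, then $T_1$ is the smallest, and $\mathrm{in}(\Phi)$ vanishes at $\beta(x)+c/N$. Hence $\dim_KV\le(N^p-\eta(S_+))+(N^p-\eta(S_-+c/N))$.
\end{proof}

The second lemma describes the limit of a curve. In the language of floor diagrams \cite{BM}, the sets $F_u$ are the floors, and every elevator ends on a floor in both directions.

\begin{LEM}\label{floors}
Suppose that $B$ is simple of positive dimension and that $c$ is not torsion. Let $X\subset A$ be a curve over $K$. There are subsets $F_u\subset B$, for $u\in\Q$, with the following properties.
\begin{enumerate}
\item $F_u$ is a curve for finitely many classes $u\in\Q/\Z$ and is empty otherwise. Moreover $F_{u+1}=F_u+c$.
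\item $F_u$ lies in the closure of $\{\beta(x):x\in\widetilde X,\ \val(x)=u\}$.
\item If $x\in\widetilde X$, then either $\beta(x)\in F_{\val(x)}$, or $\beta(x)\in F_u\cap F_{u'}$ for some $u<u'$.
\item $F_u\cap F_{u'}\ne\emptyset$ for some $u<u'$.
\end{enumerate}
\end{LEM}

\begin{proof}
Make a base change $q=t^e$, with $e\geq3$, over which $X$ is defined. Mumford's model of $A$ over the $t$-disc is proper. It is the quotient, by the period $(q,c)$, of a smooth space whose central fiber is a chain of $\mathbb P^1$-bundles $P_i\to B$, $i\in\Z$. Consecutive bundles meet along a section, and the union of these sections is the double locus. The period maps $P_i$ to $P_{i+e}$ and covers the translation by $c$. A point $x\in G(K)$ specializes to a point lying over $\beta(x)$. This point is in $P_i$ and off the double locus if $\val(x)=i/e$, and it is on the double locus if $e\val(x)\notin\Z$.

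Let $\mathcal X$ be the preimage in this smooth space of the closure of $X$. It has pure dimension two. Since $P_i$ is a Cartier divisor, $\mathcal X\cap P_i$ is empty or of pure dimension one.

We may assume that the double locus contains no curve of $\mathcal X$. Indeed, along each component of the central fiber of the normalization of $\mathcal X$, the ratio of the orders of $z$ and $q$ is rational, and only finitely many ratios occur modulo $\Z$. Replace $e$ by a multiple which clears their denominators. A component of the new central fiber of $\mathcal X$ which is not contracted in $B$ dominates an old component. So some $z/t^i$ is a unit at its generic point, and it is not contained in the double locus. A component contracted in $B$ is a fiber of some $P_i$, and is not contained in the double locus either.

Let $F_{i/e}$ be the union of the images in $B$ of the non-contracted components of $\mathcal X\cap P_i$. Let $F_u$ be empty if $eu\notin\Z$. Then (1) is clear. Property (2) holds because every point of the central fiber of $\mathcal X$ is the specialization of a point of $\widetilde X$.

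Suppose that $\mathcal X$ contains the point of $P_i\cap P_{i+1}$ lying over $b\in B$. Some component of $\mathcal X\cap P_{i+1}$ passes through this point. So either $b\in F_{(i+1)/e}$, or $\mathcal X$ contains the whole fiber of $P_{i+1}$ over $b$. In the second case we repeat the argument with $i+1$ in place of $i$. The process stops, since otherwise $\mathcal X\cap P_0$ would contain the fibers over $b-nc$ for all large $n$, and these are distinct. The same argument works for decreasing $i$. Thus $b\in F_u\cap F_{u'}$ with $u\le i/e<u'$.

Now let $x\in\widetilde X$ with $\beta(x)\notin F_{\val(x)}$. Then $x$ specializes either to the double locus or into a fiber contained in $\mathcal X$. In both cases $\mathcal X$ meets the double locus over $\beta(x)$, and (3) follows.

For (4) it remains to see that $\mathcal X$ meets the double locus. Otherwise $G$ would contain a complete irreducible curve, and the line bundle $c\in\mathrm{Pic}^0(B)$ would become trivial on its normalization $\Gamma$. But $\Gamma\to B$ is non-constant and $B$ is simple, so $\mathrm{Pic}^0(B)\to\mathrm{Pic}^0(\Gamma)$ has finite kernel. This contradicts the assumption on $c$.
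\end{proof}

To prove the claim we follow a finite set of marked points on the curve through successive degenerations. At each step, either the points separate into two large groups, or many of them lie on elevators and are replaced by the two ends.

\begin{proof}[Proof of Claim \ref{claim}]
For $\mathbf a=(a_1,\dots,a_r)\in A^r$ and $\lambda\in\Z^r$, write $\mathbf a(\lambda)=\sum\lambda_ia_i$. Fix $p_0\ge1$. We prove the following by induction on $n$, for every $r\geq0$, every finite non-empty $\Sigma\subset\Z^r$, and very general $(A,\Theta,\mathbf a)$ with $\dim A=n$.
\begin{enumerate}
\item[$(*)$] Every translate $S$ of $\mathbf a(\Sigma)$ has $\eta(S)\ge\min\{|\Sigma|,2^n\}$.
\item[$(**)$] If $n\ge p_0$ and $2^{n-p_0}|\Sigma|\le4^{p_0}$, then every curve $X\subset A$ containing a translate of $\mathbf a(\Sigma)$ has
$$\eta(X)\ge(4/3)^{(n-p_0)/2}\,|\Sigma|^{1/2}.$$
\end{enumerate}
The claim follows from $(**)$ with $n=b$, $p_0=\lceil b/3\rceil$ and $|\Sigma|=1$. Statement $(*)$ is trivial for $n=0$, and it implies $(**)$ for $n=p_0$.

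For a fixed degree of $X$, the locus in moduli of the $(A,\Theta,\mathbf a)$ admitting a counterexample is Zariski closed. Indeed, the relative Chow variety is proper, and $\eta$ can only drop when the support of a cycle specializes. The same holds for $(*)$. So it suffices to prove each statement for a single $(A,\Theta,\mathbf a)$ over $K$, which may depend on $\Sigma$.

Let $n=p+1$. Choose $(B,c_1,\dots,c_r,c)$ very general with $\dim B=p$, so that the inductive hypothesis holds for all finite subsets of $\Z^r$ and $\Z^{r+1}$. Let $A$ be the degeneration attached to $(B,c)$, and write $\mathbf c=(c_1,\dots,c_r)$. Choose $\gamma\in\Q^r$ such that the numbers $\gamma\cdot\lambda$, for $\lambda\in\Sigma$, are distinct and lie in an interval of length $1/2$. Put $a_i=(q^{\gamma_i},c_i)$. Any translate of $\mathbf a(\Sigma)$ then lifts to points $x_\lambda\in G(K)$ with
$$\val(x_\lambda)=u_*+\gamma\cdot\lambda,\qquad\beta(x_\lambda)=b_0+\mathbf c(\lambda),$$
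for some $u_*\in\Q$ and $b_0\in B$. We are free to translate by multiples of the $N$-torsion point $(q^{1/N},c/N)$. This shifts all valuations by a multiple of $1/N$ and changes $b_0$.

To prove $(*)$, translate so that all the $\val(x_\lambda)$ lie in $J$. Choose an irrational $u_0$ which divides them into groups of sizes $\lfloor|\Sigma|/2\rfloor$ and $\lceil|\Sigma|/2\rceil$. By Lemma \ref{horace} and induction,
$$\eta(S)\ge\min\{\lfloor|\Sigma|/2\rfloor,2^p\}+\min\{\lceil|\Sigma|/2\rceil,2^p\}=\min\{|\Sigma|,2^{p+1}\}.$$

We turn to $(**)$, with $p\ge p_0$. By Lemma \ref{floors}(3), for each $\lambda\in\Sigma$ there is a set $E_\lambda\subset\Q$, either equal to $\{\val(x_\lambda)\}$ or of cardinality two, such that
\begin{equation}\label{ends}
b_0+\mathbf c(\lambda)\in F_u\quad\text{for all }u\in E_\lambda .
\end{equation}
The singletons among the $E_\lambda$ are distinct modulo $\Z$. If $|\Sigma|=1$, we use Lemma \ref{floors}(4) instead, and change $b_0$, to obtain \eqref{ends} with $|E_\lambda|=2$.

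A given rational number falls outside $J+\Z$ for at most $4$ of the $N$ shifts by multiples of $1/N$. Since $8/N=1/9$, after a suitable translation the set
$$\Sigma'=\{\lambda\in\Sigma:E_\lambda\subset J+\Z\}$$
has cardinality $m\ge\frac89|\Sigma|$. Note that $m=1$ only if $|\Sigma|=1$.

For an irrational $u_0$, let $J_+$ and $J_-$ be the parts of $J$ above and below $u_0$. Put
$$\Sigma_\pm=\{(\lambda,-l)\in\Sigma'\times\Z:\ E_\lambda\cap(J_\pm+l)\ne\emptyset\},\qquad X_\pm=\bigcup_{u\in J_\pm\cap\Q}F_u .$$
Then $|\Sigma_\pm|\le2|\Sigma|$. If $\Sigma_\pm$ is non-empty, \eqref{ends} and Lemma \ref{floors}(1) show that $X_\pm$ is a curve containing $b_0+(\mathbf c,c)(\Sigma_\pm)$. By Lemma \ref{horace}, Lemma \ref{floors}(2) and induction,
$$\eta(X)\ge(4/3)^{(p-p_0)/2}\big(|\Sigma_+|^{1/2}+|\Sigma_-|^{1/2}\big).$$
As $\frac32\cdot\frac89=\frac43$, it remains to find $u_0$ such that
\begin{equation}\label{gain}
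|\Sigma_+|^{1/2}+|\Sigma_-|^{1/2}\ge(3m/2)^{1/2}.
\end{equation}
For $\lambda\in\Sigma'$ write $\min E_\lambda=e_\lambda+l_\lambda$, with $e_\lambda\in J$ and $l_\lambda\in\Z$.

Suppose first that no value is taken by more than $2m/3$ of the $e_\lambda$. Then we can choose $u_0$ with at least $m/6$ of the $e_\lambda$ on each side. Inequality \eqref{gain} follows, because $\sqrt{1/6}+\sqrt{5/6}>\sqrt{3/2}$.

Suppose instead that a value $e_*$ is taken by $m'>2m/3$ of the $e_\lambda$. Choose $u_0$ larger than $e_*$ and sufficiently close to it. Every $\lambda\in\Sigma'$ contributes at least one element to the disjoint union $\Sigma_+\sqcup\Sigma_-$. If $e_\lambda=e_*$ and $|E_\lambda|=2$, then $\lambda$ contributes two elements, since $\max E_\lambda$ lies either in $J+l$ with $l\ne l_\lambda$, or in $J_++l_\lambda$.

At most one of the $m'$ indices with $e_\lambda=e_*$ has $|E_\lambda|=1$, and none does if $m=1$. So $|\Sigma_+|+|\Sigma_-|=2$ if $m=1$, while for $m\geq 2$
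$$|\Sigma_+|+|\Sigma_-|\ge m+m'-1\ge m+\lfloor2m/3\rfloor\ge3m/2 .$$
In both cases \eqref{gain} holds.
\end{proof}

\end{document}
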